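\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Ind{\operatorname{Ind}}
\def\Irr{\operatorname{Irr}}
\def\GL{\mathrm{GL}}

\begin{document}

\title[A short proof of Howe duality]
{A short proof of Howe duality\\ in classical theta correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F27, Secondary 22E50}

\begin{abstract}
We give a short proof of Howe duality for symplectic-orthogonal,
metaplectic-orthogonal and unitary dual pairs over any nonarchimedean
local field of characteristic not $2$. It uses neither the doubling
method nor induction on the dimension. Together with a brief comparison
of exponents, it yields the theorems of Gan and Takeda on tempered
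representations and on almost equal rank pairs.
\end{abstract}

\maketitle

\section{\bf Introduction}

Fix a nonarchimedean local field $F$ with $\operatorname{char}F\ne2$, and
a field extension $E/F$ of degree at most $2$. Let $\epsilon=\pm1$, and
let $V$ and $W$ be nondegenerate $\epsilon$-Hermitian and
$-\epsilon$-Hermitian spaces over $E$, of dimensions $m$ and $n$
respectively. Put
\[
 s=\frac{m-(n+\epsilon_0)}{2},\qquad\text{where}\quad
 \epsilon_0=\begin{cases}\epsilon&\text{if $E=F$,}\\
 0&\text{if $E\ne F$.}\end{cases}
\]
We write $G(W)$ and $H(V)$ for the two isometry groups, except that a
symplectic group paired with an odd orthogonal group is replaced by its
metaplectic double cover. Representations are smooth and complex, and
those of a cover are genuine.

\vskip 5pt

Let $\omega$ be a Weil representation of $G(W)\times H(V)$. For
$\pi\in\Irr G(W)$, the largest $\pi$-isotypic quotient of $\omega$ is
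written $\pi\otimes\Theta(\pi)$. The representation $\Theta(\pi)$ of
$H(V)$ has finite length \cite{k86}, and $\theta(\pi)$ denotes its
largest semisimple quotient. Howe \cite{h79} conjectured the following.

\vskip 5pt
\noindent\underline{\bf Howe Duality for $G(W)\times H(V)$}
\vskip 5pt
\noindent (i) Every nonzero $\theta(\pi)$ is irreducible.
\vskip 5pt
\noindent (ii) A nonzero $\theta(\pi)$ determines $\pi$ up to isomorphism.
\vskip 10pt

Waldspurger \cite{w90} proved this in odd residue characteristic. Without
that restriction, Gan and Takeda proved it for tempered representations
\cite[Theorem 1.2]{gt1} and for $|m-(n+\epsilon_0)|\le1$
\cite[Theorem 1.3]{gt1}, and then in general \cite{gt2}. We shall prove
the following two theorems.

\begin{theorem}\label{T:howe}
Howe duality holds for $G(W)\times H(V)$, for all $m$ and $n$.
\end{theorem}

\begin{theorem}\label{T:temp}
Suppose that $m\le n+\epsilon_0+1$. If $\pi\in\Irr G(W)$ is tempered,
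then $\theta(\pi)$ is tempered or zero.
\end{theorem}

Together they contain Theorems 1.2 and 1.3 of \cite{gt1} in full. The
statements are known, and our contribution is the proof of Theorem
\ref{T:howe}.

\vskip 5pt

Here is the idea. By symmetry one may assume $s\le0$. Let $W'$ be the sum
of $W$ and $m$ hyperbolic planes. We construct two injective maps
\[
 \Irr G(W)\xrightarrow{\ \Lambda\ }\Irr G(W')
 \xleftarrow{\ \Sigma\ }\Irr H(V).
\]
The representation $\Lambda(\pi)$ is the unique irreducible submodule of
the representation induced from $\pi$ and a fixed character of
$\GL_m(E)$. The representation $\Sigma(\sigma)$ is the constituent of
maximal rank in the big theta lift of $\sigma$ to $G(W')$. We then show
that
\[
 \Hom_{G(W)\times H(V)}(\omega,\pi\otimes\sigma)\hookrightarrow
 \Hom_{G(W')}(\Sigma(\sigma),\Lambda(\pi)),
\]
and Schur's lemma finishes the proof. This embedding comes from Fubini's
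theorem: if a Schwartz function on $\End_E(V)$ has integral zero over
every $H(V)$-orbit of invertible elements, then its total integral is
zero.

\vskip 5pt

Let us describe the closest earlier work and what we take from it.

\begin{enumerate}[$\bullet$]
\item The proofs in \cite{gt1,gt2} start from the doubling see-saw. They
need Rallis' description of the theta lift of a character, the theorem
that this lift is a quotient of a degenerate principal series, the
Kudla--Rallis filtration of that series, the MVW involution, and Kudla's
filtration. In addition, \cite{gt1} uses the multiplicity one theorem of
\cite{lst}, and \cite{gt2} treats the representations on the boundary by
a separate induction on $\dim W$. The later proofs of Gan--Sun \cite{gsun}
(for quaternionic pairs, without the MVW involution) and of Droschl
\cite{d1,d2} also rest on doubling. Our proof of Theorem \ref{T:howe}
uses none of these ingredients. Beyond generalities on smooth
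representations, it needs the formulas of the mixed model, the geometric
lemma, and an irreducibility criterion of Zelevinsky.

\vskip 5pt

\item The idea of going up a Witt tower and recovering a representation
from an induced one is found in Roberts \cite[Theorem 4.4]{rob} and in
\cite[\S3]{gt1}. There one follows the small theta lift, so Howe duality
must already be known high in the tower. We follow $\Sigma(\sigma)$
instead, and never need to know whether it is a quotient of the big theta
lift.

\vskip 5pt

\item The construction of $\Sigma(\sigma)$ comes from the theory of rank
of Howe \cite{h82} and Li \cite{li}, and the twisted Jacquet module
computation behind it is standard; compare \cite{kr}. Over finite fields,
the constituent of maximal rank defines the eta correspondence of
Gurevich and Howe \cite{gh}. To our knowledge, the displayed embedding
and its use to prove Howe duality are new.

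\vskip 5pt

\item The construction of $\Lambda$ uses the maximality argument of
Jantzen \cite{j} and M\'{\i}nguez \cite{mi}, which also appears in
\cite[Lemma 5.2]{gt2}. As in Lapid--Tadi\'c \cite{lt}, we apply it to a
set of cuspidal representations at once.

\vskip 5pt

\item For Theorem \ref{T:temp} we do use Kudla's filtration. The proof is
the familiar comparison of exponents \cite{rob,mu,gs,gi1}, reduced to the
eigenvalues of one central element.
\end{enumerate}

\vskip 10pt

\section{\bf Proof of Theorem \ref{T:howe}}

We first fix conventions. The Weil representation depends on a nontrivial
additive character of $F$ and on a pair of unitary characters
$(\chi_V,\chi_W)$ of $E^\times$; see \cite{k94} and \cite[\S3]{gi1}.
These data stay fixed when $W$ and $V$ vary in their Witt towers. We write
$G=G(W)$, $H=H(V)$ and $\GL_k=\GL_k(E)$, and $|\cdot|$ is the normalized
absolute value of $E$.

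The stabilizer of a $k$-dimensional isotropic subspace has as Levi factor
the product of $\GL_k$ and a smaller group in the same tower. We denote
normalized induction from it by $\tau\rtimes\pi_0$, and the normalized
Jacquet functor by $R_k$. We set $R_k=0$ if $k$ exceeds the Witt index.
Normalized induction for general linear groups is written $\times$. In a
metaplectic group, unipotent radicals are lifted canonically, and genuine
representations of the cover of $\GL_k$ are identified with
representations of $\GL_k$ through the usual unitary genuine character
\cite[\S2]{gs}. We omit that character from all formulas.

\vskip 5pt

If $V$ or $W$ is zero, then $\omega$ is one-dimensional and there is
nothing to prove. Otherwise put
\[
 W'=X\oplus W\oplus X^*,\qquad G'=G(W'),
\]
where $X$ and $X^*$ are isotropic spaces of dimension $m$, in duality
with each other and orthogonal to $W$. Define a character of $\GL_m$ by
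\[
 \xi=(\chi_V\circ\det)\,|\det|^{s-\frac m2}.
\]
The theorem rests on two propositions. The first is the main point, and
is proved in Section \ref{S:rank}.

\begin{prop}\label{P:rank}
There is an injective map $\Sigma:\Irr H\to\Irr G'$ such that, for all
$\pi\in\Irr G$ and $\sigma\in\Irr H$, one has a linear injection
\[
 \Hom_{G\times H}(\omega,\pi\otimes\sigma)\hookrightarrow
 \Hom_{G'}(\Sigma(\sigma),\xi\rtimes\pi).
\]
\end{prop}

The second does not involve the Weil representation.

\begin{prop}\label{P:socle}
Suppose that $s\le0$. For each $\pi\in\Irr G$, the representation
$\xi\rtimes\pi$ has exactly one irreducible submodule $\Lambda(\pi)$.
The map $\Lambda:\Irr G\to\Irr G'$ is injective.
\end{prop}

Its proof uses two standard results.

\vskip 5pt
\noindent{\bf The geometric lemma.}
Let $\tau\in\Irr\GL_k$, and let $\pi_0$ be an irreducible representation
of a group in the tower of $G$. In the Grothendieck group,
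\begin{equation}\label{E:geom}
 R_j(\tau\rtimes\pi_0)=
 \sum(\tau_1\times\tau_4\times\tau_3^*)\otimes(\tau_2\rtimes\pi_1).
\end{equation}
The sum is over integers $k_i\ge0$ with $k_1+k_2+k_3=k$ and
$k_1+k_3+k_4=j$, over the constituents $\tau_1\otimes\tau_2\otimes\tau_3$
of the Jacquet module of $\tau$ for
$\GL_{k_1}\times\GL_{k_2}\times\GL_{k_3}$, and over the constituents
$\tau_4\otimes\pi_1$ of $R_{k_4}(\pi_0)$, counted with multiplicity. Here
$\tau_3^*$ is the Galois conjugate of $\tau_3^\vee$. (Some conventions
for the metaplectic group add a unitary twist, which would not affect the
argument.) This is \cite[Theorem 5.2]{bz2}, made explicit in \cite{t},
and in \cite{ban,mt,hm} for even orthogonal, unitary and metaplectic
groups.

\vskip 5pt
\noindent{\bf Zelevinsky's criterion.}
The irreducible representations $\langle\mathfrak a\rangle$ of the groups
$\GL_k$ are parametrized by multisets $\mathfrak a$ of segments of
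cuspidal representations, and the segments in $\mathfrak a$ make up the
cuspidal support of $\langle\mathfrak a\rangle$. Two segments are linked
if their union is a segment and neither contains the other. If no segment
of $\mathfrak a$ is linked to a segment of $\mathfrak b$, then
$\langle\mathfrak a\rangle\times\langle\mathfrak b\rangle
\cong\langle\mathfrak a+\mathfrak b\rangle$. See
\cite[Theorem 6.1 and Proposition 8.5]{z}.

\begin{proof}[Proof of Proposition \ref{P:socle}]
We have $\xi=\langle\Delta\rangle$ for the segment
\[
 \Delta=\bigl\{\chi_V|\cdot|^{s-m+\frac12},\
 \chi_V|\cdot|^{s-m+\frac32},\ \dots,\ \chi_V|\cdot|^{s-\frac12}\bigr\}.
\]
Since $s\le0$, all its exponents are negative. Say that
$\tau\in\Irr\GL_k$, $k\ge0$, is \emph{supported in $\Delta$} if every
member of its cuspidal support belongs to $\Delta$. For a finite length
representation $A$ of a group in the tower of $G$, let $D_j(A)$ be the
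sum, with multiplicities, of the constituents of $R_j(A)$ whose
$\GL_j$-factor is supported in $\Delta$. This is additive in exact
sequences. Call an irreducible $\pi_0$ \emph{reduced} if $D_j(\pi_0)=0$
for all $j>0$.

\vskip 5pt

Let $\tau\in\Irr\GL_k$ be supported in $\Delta$, and let $\pi_0$ be
reduced. A term of \eqref{E:geom} contributing to $D_j$ must have
$k_3=0$, since the cuspidal support of $\tau_3^*$ has positive exponents.
It must have $k_4=0$, since $\pi_0$ is reduced. Hence
\begin{equation}\label{E:top}
 D_k(\tau\rtimes\pi_0)=\tau\otimes\pi_0,\qquad
 D_j(\tau\rtimes\pi_0)=0\quad\text{for $j>k$.}
\end{equation}
By Frobenius reciprocity, $\tau\otimes\pi_0$ occurs in $D_k(A)$ for every
nonzero submodule $A$ of $\tau\rtimes\pi_0$. So \eqref{E:top} shows that
$\tau\rtimes\pi_0$ has exactly one irreducible submodule $L(\tau,\pi_0)$.
It also shows that $L(\tau,\pi_0)$ determines $\tau$ and $\pi_0$, because
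its last nonzero $D_j$ is $\tau\otimes\pi_0$.

\vskip 5pt

Every $\pi\in\Irr G$ is of this form. Indeed, take the largest $k\ge0$
with $D_k(\pi)\ne0$. As $R_k(\pi)$ splits into a direct sum according to
the cuspidal support on $\GL_k$, it has an irreducible quotient
$\tau\otimes\pi_0$ with $\tau$ supported in $\Delta$. The maximality of
$k$ and the transitivity of Jacquet functors imply that $\pi_0$ is
reduced. By Frobenius reciprocity, $\pi\cong L(\tau,\pi_0)$.

\vskip 5pt

Write $\tau=\langle\mathfrak a\rangle$. Each segment of $\mathfrak a$ is
contained in $\Delta$, and so is not linked to $\Delta$. Therefore
$\xi\times\tau\cong\langle\Delta+\mathfrak a\rangle$ is irreducible and
supported in $\Delta$. From the embedding
\[
 \xi\rtimes\pi\hookrightarrow(\xi\times\tau)\rtimes\pi_0
\]
we see that $\Lambda(\pi)=L(\xi\times\tau,\pi_0)$ is the only irreducible
submodule of $\xi\rtimes\pi$. It determines $\Delta+\mathfrak a$ and
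$\pi_0$, hence $\tau$ and $\pi_0$, hence $\pi$.
\end{proof}

We now deduce Theorem \ref{T:howe}. Put
\[
 d(\pi,\sigma)=\dim\Hom_{G\times H}(\omega,\pi\otimes\sigma).
\]
This is the multiplicity of $\sigma$ in $\theta(\pi)$. Thus Howe duality
says that every row and every column of the matrix $d$ has sum at most
$1$. This assertion is symmetric in $W$ and $V$. Exchanging the two
spaces changes the signs of $\epsilon_0$ and $s$, so we may assume
$s\le0$. The two propositions and Schur's lemma then give
\[
 d(\pi,\sigma)\le\dim\Hom_{G'}(\Sigma(\sigma),\Lambda(\pi))=
 \begin{cases}1&\text{if $\Sigma(\sigma)\cong\Lambda(\pi)$,}\\
 0&\text{otherwise.}\end{cases}
\]
Since $\Sigma$ and $\Lambda$ are both injective, the theorem follows.
\qed

\vskip 10pt

\section{\bf Proof of Theorem \ref{T:temp}}

Let $\varpi$ be a uniformizer of $F$, and let $z_k\in\GL_k$ be the scalar
matrix $\varpi$. We again recall two standard results.

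\vskip 5pt
\noindent{\bf Casselman's criterion.}
An irreducible representation $A$ of $G$ or $H$ is tempered if and only
if, for every $k\ge1$, all eigenvalues of $z_k$ on $R_k(A)$ have modulus
at most $1$. See \cite[Proposition III.2.2]{w03}, and \cite{bj} for
covers. For an orthogonal group one restricts to the special orthogonal
group.

\vskip 5pt
\noindent{\bf Kudla's filtration.}
The Jacquet module $R_t(\omega)$, taken for $H$, has a finite filtration
with successive quotients
\[
 \Ind_{Q_{t-a,a}\times H(V_{m-2t})\times P_a}
 ^{\GL_t\times H(V_{m-2t})\times G}A_a,
\]
where $0\le a\le t$, $a$ is at most the Witt index of $W$, and
\[
 A_a=\chi_W|{\det}_{\GL_{t-a}}|^{\frac{t-a}{2}-s}\otimes
 C_c^\infty(\GL_a)\otimes\omega_{W_{n-2a},V_{m-2t}}.
\]
Here the induction is normalized, and subscripts on $W$ and $V$ give
dimensions in their Witt towers. The parabolic subgroups
$Q_{t-a,a}\subset\GL_t$ and $P_a\subset G$ have Levi factors
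$\GL_{t-a}\times\GL_a$ and $\GL_a\times G(W_{n-2a})$, and $P_a$ is the one
defining $R_a$. Up to unitary characters and Galois conjugation, elements
$c\in\GL_a\subset Q_{t-a,a}$ and $b\in\GL_a\subset P_a$ act on
$C_c^\infty(\GL_a)$ by $f(x)\mapsto f(c^{-1}xb)$. See
\cite[Theorem 2.8]{k86}, \cite[Chapitre 3, IV.5]{mvw}, and
\cite[Lemma C.2]{gi1} for this normalization.

\vskip 5pt

Now let $s\le\frac12$ and let $\pi$ be tempered. Suppose that $\omega$ has
a quotient $\pi\otimes\sigma$ with $\sigma$ irreducible and not tempered.
For some $t\ge1$, the element $z_t$ has an eigenvalue $\mu$ of modulus
greater than $1$ on $R_t(\sigma)$. The generalized eigenspace is a direct
summand, so $R_t(\sigma)$ has an irreducible quotient
$\tau\otimes\sigma_0$ with $\tau(z_t)=\mu$.

Then $R_t(\omega)$ maps onto $\tau\otimes\sigma_0\otimes\pi$, and hence so
does some $\Ind A_a$. Taking contragredients and applying Frobenius
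reciprocity, we get a nonzero equivariant map
\[
 R_{Q_{t-a,a}}(\tau^\vee)\otimes\sigma_0^\vee\otimes R_a(\pi^\vee)
 \longrightarrow A_a^\vee,
\]
where $R_{Q_{t-a,a}}$ is the normalized Jacquet functor of $Q_{t-a,a}$.
Consider the central element $(z_t,1,z_a)$ of the Levi subgroup. The
source has finite length, and since $\pi^\vee$ is tempered, all
eigenvalues of this element on it have modulus less than $1$. On the
target, the element acts by a scalar of modulus
\[
 |\varpi|^{-(t-a)\left(\frac{t-a}{2}-s\right)}\ge1,
\]
because $t-a$ is a nonnegative integer and $s\le\frac12$. This is a
contradiction. \qed

\vskip 10pt

\section{\bf Proof of Proposition \ref{P:rank}}\label{S:rank}

No assumption on $s$ is needed in this section. Let $P\subset G'$ be the
stabilizer of $X$, let $N$ be its unipotent radical, and let $N_0$ be the
central subgroup of $N$ consisting of the elements that are trivial on
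$X\oplus W$. Since $\dim X=\dim V$, we may identify $X$ with $V$ as a
vector space. We write $\iota(a)$ for the element of the Levi factor of
$P$ given by $a\in\GL(V)$.

Let $B$ be the space of all $\epsilon$-Hermitian forms on the vector space
$V$. The trace pairing gives a $\GL(V)$-equivariant identification
$\beta\mapsto\psi_\beta$ of $B$ with the Pontryagin dual of $N_0$. Put
$M=\End_E(V)$. For $x\in M$, let $q(x)\in B$ be the pullback by $x$ of the
given form on $V$. Thus
\[
 H_0=q^{-1}(q(1))
\]
is the isometry group of $V$. It is closed in $M$, and $H$ is either $H_0$
or its double cover.

\vskip 5pt
\noindent{\bf The mixed model.}
The Weil representation of $G'\times H$ is realized on
$C_c^\infty(M,\omega)$, with
\begin{equation}\label{E:mixed}
\begin{aligned}
 (h\phi)(x)&=\omega(h)\phi(h^{-1}x), &&h\in H,\\
 (g\phi)(x)&=\omega(g)\phi(x), &&g\in G,\\
 (\iota(a)\phi)(x)&=\chi_V(\det a)|\det a|^{\frac m2}\phi(xa),
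   \quad&&a\in\GL(V),\\
 (u\phi)(x)&=\rho_x(u)\phi(x), &&u\in N,\\
 (w\phi)(0)&=\gamma\int_M\phi(x)\,dx.
\end{aligned}
\end{equation}
Here $w\in G'$ is a Weyl element exchanging $X$ and $X^*$ and trivial on
$W$, and $\gamma$ is a nonzero constant. The representation $\rho_x$ is
the pullback of the Heisenberg representation on the space of $\omega$
along a homomorphism from $N$ to the Heisenberg group of $W\otimes V$.
This homomorphism is trivial for $x=0$ and surjective for invertible $x$.
All we use about $\rho_x$ is that
\[
 \text{$\rho_0$ is trivial,\quad $\rho_1$ is irreducible,\quad and\quad
 $\rho_x|_{N_0}$ is the scalar $\psi_{q(x)}$.}
\]
These are the usual formulas; see \cite[Chapitre 2]{mvw}, with the
splittings of \cite{k94}, or \cite[\S7.4]{gi2} for a table in the unitary
case.

\vskip 5pt

Fix $\sigma\in\Irr H$, and put
\[
 \Omega=\omega\otimes\sigma^\vee,\qquad
 \mathcal S=C_c^\infty(M,\Omega),\qquad
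 \Theta'=\mathcal S_{H_0}\quad\text{(coinvariants).}
\]
The diagonal actions of $H$ on $\Omega$ and on
$\mathcal S=C_c^\infty(M,\omega)\otimes\sigma^\vee$ factor through $H_0$,
so this makes sense. The representation $\Theta'$ of $G'$ is the big
theta lift of $\sigma$. We use the same letter for a function in
$\mathcal S$ and for its class in $\Theta'$.

\vskip 5pt

\begin{enumerate}[$\bullet$]

\item {\em Twisted Jacquet modules.}
For a smooth $N_0$-module $A$ and $\beta\in B$, let $J_\beta(A)$ be the
largest quotient of $A$ on which $N_0$ acts by $\psi_\beta$. The Fourier
transform identifies the Hecke algebra of $N_0$ with $C_c^\infty(B)$ under
pointwise multiplication. So $A$ is the space of compactly supported
sections of a sheaf on $B$ with stalks $J_\beta(A)$ \cite[\S1]{bz1}. In
particular, $J_\beta$ is exact, and a vector whose image in every
$J_\beta(A)$ vanishes is zero. On $\mathcal S$, a function
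$f\in C_c^\infty(B)$ acts as multiplication by $f\circ q$. Restriction of
functions therefore gives
\begin{equation}\label{E:stalk}
 J_\beta(\mathcal S)=C_c^\infty(q^{-1}(\beta),\Omega).
\end{equation}

Write $J=J_{q(1)}$. By \eqref{E:stalk},
$J(\Theta')=C_c^\infty(H_0,\Omega)_{H_0}$. Replacing $\phi(x)$ by
$x^{-1}\cdot\phi(x)$ turns the action of $H_0$ on $C_c^\infty(H_0,\Omega)$
into left translation. Hence the map
\[
 I:\Theta'\longrightarrow\Omega,\qquad
 I(\phi)=\int_{H_0}(h\phi)(1)\,dh=\int_{H_0}h\cdot\phi(h^{-1})\,dh,
\]
induces an isomorphism $J(\Theta')\cong\Omega$. By exactness, it
identifies $J(A)$ with $I(A)$ for every $G'$-submodule $A$ of $\Theta'$.

The group $N\rtimes\iota(H_0)$ acts on $J(\Theta')$. From \eqref{E:mixed}
and the fact that $N$ commutes with $H$, we get
\[
 I(u\phi)=(\rho_1(u)\otimes1)I(\phi),\qquad
 I(\iota(a)\phi)=\chi_V(\det a)\,a\cdot I(\phi)
\]
for $u\in N$ and $a\in H_0$. As $\rho_1$ is irreducible, Schur's lemma
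shows that the $N$-submodules of $\Omega$ are the spaces $\omega\otimes U$,
with $U$ a subspace of $\sigma^\vee$. Such a space is
$\iota(H_0)$-stable only if $U$ is $H$-stable. Likewise, an
$N$-isomorphism
$\omega\otimes\sigma_1^\vee\to\omega\otimes\sigma_2^\vee$ has the form
$1\otimes f$, and it commutes with $\iota(H_0)$ only if $f$ commutes with
$H$. Thus \emph{$\Omega$ is an irreducible representation of
$N\rtimes\iota(H_0)$, and it determines $\sigma$.}

\vskip 5pt

\item {\em The definition of $\Sigma(\sigma)$.}
Let $Y\subset\Theta'$ be the $G'$-submodule generated by the functions
supported in $\GL(V)$, and let
\[
 K=\{\phi\in\Theta' : I(g\phi)=0\text{ for all }g\in G'\}.
\]
We define
\[
 \Sigma(\sigma)=Y/(Y\cap K).
\]
Since $H_0$ is closed in $\GL(V)$, every element of
$C_c^\infty(H_0,\Omega)$ extends to an element of
$C_c^\infty(\GL(V),\Omega)$. Hence $I(Y)=\Omega$. As $I(K)=0$, we obtain
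$J(\Sigma(\sigma))\cong\Omega$. So $\Sigma(\sigma)$ is nonzero and
determines $\sigma$.

To see that it is irreducible, let $A\subset Y$ be a $G'$-submodule not
contained in $K$. Then $I(A)\ne0$, so $I(A)=\Omega$ and $J(\Theta'/A)=0$.
Conjugating by $\iota(\GL(V))$, we find that $J_\beta(\Theta'/A)=0$ for
all $\beta\in q(\GL(V))$. Now let $\phi$ be supported in $\GL(V)$. For
every other $\beta$, its image in $J_\beta(\mathcal S)$ is zero by
\eqref{E:stalk}. Thus $\phi$ vanishes in $J_\beta(\Theta'/A)$ for all
$\beta\in B$, so its class lies in $A$. Hence $A=Y$.

We have now constructed an injective map $\Sigma:\Irr H\to\Irr G'$.

\vskip 5pt

\item {\em Evaluation at the origin.}
Let $\pi\in\Irr G$. Contraction with $\sigma^\vee$ embeds
$\Hom_{G\times H}(\omega,\pi\otimes\sigma)$ in the space of
$G$-equivariant, $H_0$-invariant linear maps $\ell:\Omega\to\pi$. For such
an $\ell$, put
\[
 T_\ell(\phi)(g)=\ell\bigl((g\phi)(0)\bigr),\qquad
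 \phi\in\mathcal S,\ g\in G'.
\]
This depends only on the class of $\phi$ in $\Theta'$. The modulus
character of $P$ is $\delta_P(\iota(a))=|\det a|^{n+m+\epsilon_0}$, so
\[
 \chi_V(\det a)|\det a|^{\frac m2}=\xi(a)\,\delta_P(\iota(a))^{\frac12}.
\]
By \eqref{E:mixed}, $T_\ell$ is therefore a $G'$-map
$\Theta'\to\xi\rtimes\pi$, and
\begin{equation}\label{E:w}
 T_\ell(\phi)(w)=\gamma\int_M\ell(\phi(x))\,dx.
\end{equation}

\vskip 5pt

\item {\em $T_\ell$ vanishes on $K$.}
Let $\phi\in\mathcal S$ represent an element of $K$. For $a\in\GL(V)$,
apply $\ell$ to the equation $I(\iota(a)\phi)=0$. Since $\ell$ is
$H_0$-invariant and $H_0$ is unimodular, this gives
\[
 \int_{H_0}\ell(\phi(ha))\,dh=0.
\]
The function $\ell\circ\phi$ on $M$ is compactly supported and takes
finitely many values, and the complement of $\GL(V)$ in $M$ has measure
zero. So, for a suitable invariant measure $d\dot a$ on
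$H_0\backslash\GL(V)$, Fubini's theorem gives
\[
 \int_M\ell(\phi(x))\,dx=
 \int_{H_0\backslash\GL(V)}|\det a|^m
 \int_{H_0}\ell(\phi(ha))\,dh\,d\dot a=0.
\]
By \eqref{E:w}, $T_\ell(\phi)(w)=0$. As $K$ is $G'$-stable, we also have
$T_\ell(\phi)(wg)=T_\ell(g\phi)(w)=0$ for every $g\in G'$. Hence
$T_\ell(\phi)=0$.

\vskip 5pt

\item {\em If $\ell\ne0$, then $T_\ell$ does not vanish on $Y$.}
Choose $v\in\Omega$ with $\ell(v)\ne0$, and a nonempty compact open subset
$C$ of $\GL(V)$. Let $\phi$ be equal to $v$ on $C$ and to $0$ elsewhere.
Its class lies in $Y$, and \eqref{E:w} gives
\[
 T_\ell(\phi)(w)=\gamma\operatorname{vol}(C)\,\ell(v)\ne0.
\]
\end{enumerate}

\vskip 5pt

By the last two steps, $\ell\mapsto T_\ell|_Y$ defines a linear injection
into $\Hom_{G'}(\Sigma(\sigma),\xi\rtimes\pi)$. This proves Proposition
\ref{P:rank}, and with it Theorem \ref{T:howe}. \qed

\vskip 10pt

\end{document}
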